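# Ben Efraim's isoperimetric conjecture for the symmetric group holds up to an additive constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ben Efraim conjectured that initial segments of the lexicographic order minimise the edge boundary in the transposition graph on $S_n$. We prove this for every $n$ and every set size, up to an absolute additive constant. We prove it exactly for all sizes divisible by a fixed integer, and for all sizes $j\cdot k!$ with $j\le k+1$. In particular, cosets of $S_k$ are optimal in $S_n$ for all $k\le n$.

## 1. Introduction

Let $\Gamma_n$ be the graph on $S_n$ in which two permutations are adjacent if they differ by a transposition. For $A\subseteq S_n$, let $e(A)$ be the number of edges inside $A$, and let $\partial A$ be the set of edges leaving $A$. Thus $|\partial A|=\binom n2|A|-2e(A)$. Let $I_m$ consist of the first $m$ permutations in lexicographic order.

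**Conjecture** (Ben Efraim; see [1, 3]). Every $A\subseteq S_n$ satisfies $|\partial A|\ge|\partial I_{|A|}|$.

### Previous results

To our knowledge, the best previous results for arbitrary sets are the following.

- The spectral gap of $\Gamma_n$, found by Diaconis and Shahshahani [2], gives the conjecture when $(n-1)!$ divides $|A|$.
- Ellis, Filmus and Friedgut [3] proved it when $|A|=(n-t)!$ and $n$ is sufficiently large in terms of $t$. They also proved an asymptotic version for sets of size $n!/\mathrm{poly}(n)$.
- Log-Sobolev inequalities apply to all sizes but lose a multiplicative constant. See Lee and Yau [7] and Salez [8]; the latter gives $|\partial A|\ge \frac{\log2}{4}\frac{n}{\log n}|A|\log(n!/|A|)$.

### New results

**Theorem 1.** For all $n,k\ge1$ and all $A\subseteq S_n$,
$$2e(A)\le\Big(\tbinom k2-1\Big)|A|+\frac{|A|^2}{k!}.$$
Consequently the conjecture holds whenever $|A|=j\cdot k!$ with $1\le j\le k+1$.

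**Theorem 2.** There is an absolute constant $h\in\mathbb N$ with the following properties.

(a) Every $A\subseteq S_n$, for every $n$, satisfies $|\partial A|\ge|\partial I_{|A|}|-(h+1)!/4$.

(b) The conjecture holds whenever $h!$ divides $|A|$.

(c) If the conjecture holds for all sets of size at most $(h+1)!$, then it holds in full.

Part (b) solves the edge-isoperimetric problem completely for a family of multislices.

**Corollary 3.** Let $n-t\ge h$. Join two distinct injections $[t]\to[n]$ if they differ by a transposition of $[n]$. In this graph, lexicographic initial segments of every size have minimum edge boundary.

To deduce this, pull sets back to $S_n$. Sizes and boundaries are multiplied by $(n-t)!$, and initial segments go to initial segments.

We do not prove that the error in (a) is zero. Part (c) reduces that question to a finite computation, but we have neither computed $h$ nor carried out that computation.

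### Method

We use induction on sections, as Ellis and Leader [4] did for antipodal subsets of the cube. Their hypothesis is not inherited by sections. They therefore prove a stronger inequality for a larger class of sets, with a correction term calibrated on the extremal examples. The induction is closed by choosing a good coordinate, taking complements, and applying Hart's inequality [6] for the extremal function.

Correction terms appear twice in our argument. In Theorem 1, the term $|A|^2/k!$ makes every union of cosets of $S_k$ in $S_{k+1}$ tight. In the stability result, Theorem 5, the hypothesis is again not inherited by sections, and a convex correction term forces the sections of a smallest counterexample to inherit it. Identity (3) below plays the role of Hart's inequality. Averaging over coordinates is familiar from the martingale method [7].

We quote two results, the spectrum of $\Gamma_n$ and a theorem of Filmus [5]. Both are stated, and used only, in Section 5.2.

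## 2. Preliminaries

### Faces and sections

A *face of order $k$* is a nonempty subset of $S_n$ obtained by prescribing the values at $n-k$ positions. It induces a copy of $\Gamma_k$, and it is *proper* if $k<n$. The faces $T_{ij}=\{\sigma:\sigma(i)=j\}$ are called *cells*. A permutation outside a cell has exactly one neighbour in that cell. Hence
$$\text{a permutation outside a face has at most one neighbour in that face.}\tag{1}$$

Call $A$ *reduced* if it lies in no cell. Any set with at least two elements becomes reduced when we pass to the smallest face containing it.

The *sections* of $A$ are the sets $A_{ij}=A\cap T_{ij}$. Let $e_i(A)$ count the edges inside $A$ whose ends differ at position $i$. Then
$$e(A)=e_i(A)+\sum_je(A_{ij}),\qquad \sum_ie_i(A)=2e(A),\qquad e_i(A)\le\sum_{j<j'}\min\{|A_{ij}|,|A_{ij'}|\}.\tag{2}$$
We write $D(A)=2e(A)/|A|$ for the average degree.

### The conjectured profile

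Put $F(m)=e(I_m)$, which does not depend on $n$. Let $\rho(x)=\{x\}(1-\{x\})$, where $\{x\}$ is the fractional part. The function $\rho$ is even and $1$-periodic. For $a,b\in[0,1]$,
$$\rho(a)+\rho(b)-\rho(a+b)=2\min\{ab,(1-a)(1-b)\}.\tag{3}$$
In particular, $\rho$ is subadditive. Define
$$G_k(m)=\Big(\tbinom k2-1\Big)m+\frac{m^2}{k!},\qquad R_k(m)=\sum_{l=2}^k(l-1)\,l!\,\rho(m/l!).$$
Then $R_k$ is $k!$-periodic, $0\le R_k\le(k+1)!/4$, and
$$G_k(m)-G_{k-1}(m)=(k-1)\,m\,(1-m/k!).\tag{4}$$

**Lemma 4.** If $0\le m\le(k+1)!$, then $2F(m)=G_k(m)-R_k(m)$.

*Proof.* The case $k=1$ is immediate. For $k\ge2$, write $m=q\,k!+b$ with $0\le b<k!$. The set $I_m$ consists of $q$ faces of order $k$ and an initial segment of size $b$ in another. Any two of these faces are joined by a perfect matching. Therefore
$$2F(m)-2F(b)=q\tbinom k2k!+q(q-1)k!+2qb=G_k(m)-G_k(b).$$
By induction and (4), $G_k(b)-2F(b)=R_k(b)=R_k(m)$. ∎

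The lemma shows that $F$ is superadditive. So a smallest counterexample to the conjecture is connected, and if it has size $m$ it lies in a face of order at most $2m$. This is why Theorem 2(c) leaves only a finite computation.

### A quadratic form

When $k$ is fixed, write $K=k!$. Inner products and norms use counting measure. Let $M$ be the adjacency matrix of $\Gamma_n$, and set
$$\mathcal E(f,g)=\Big(\tbinom k2-1\Big)\langle f,g\rangle+\frac{(\sum f)(\sum g)}K-\langle f,Mg\rangle,\qquad \mathcal E(f)=\mathcal E(f,f).$$
We identify sets and single permutations with their indicator functions. Then $\mathcal E(A)=G_k(|A|)-2e(A)$. For disjoint sets $X,Y$ joined by $e(X,Y)$ edges,
$$\mathcal E(X\cup Y)=\mathcal E(X)+\mathcal E(Y)+2|X||Y|/K-2e(X,Y).\tag{5}$$
If $\deg_W(\sigma)$ is the number of neighbours of $\sigma$ in $W$, then
$$\mathcal E(W,\sigma)=\Big(\tbinom k2-1\Big)1_W(\sigma)+|W|/K-\deg_W(\sigma).\tag{6}$$

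When $n=k+1$, formula (6) gives $\mathcal E(T,\cdot)=0$ for every cell $T$. In that case we also have $\mathcal E(S_n\setminus A)=\mathcal E(A)$.

## 3. Proof of Theorem 1

Let $A$ be a counterexample of smallest size $m$, over all $n$ and $k$. By (4), $G_k(m)$ is minimised over $k$ when $k!\le m\le(k+1)!$. Since $G_1(m)=m(m-1)$, we have $m\ge3$. So we may assume
$$k\ge2,\qquad m=xK,\qquad 1<x\le k+1,\qquad \mathcal E(A)<0.$$
Take $A$ reduced, and note that $n\ge k+1$. If $n=k+1$, then complementation and minimality give $x\le(k+1)/2$.

By (2), some position $i$ has $e_i(A)\le 2e(A)/n$. Let $A_1,\dots,A_N$ be the nonempty sections at this position, with $|A_j|=\gamma_jK$ and $\gamma_1\ge\dots\ge\gamma_N$. Put $B_j=\bigcup_{l>j}A_l$ and $|B_j|=b_jK$. By (1), (5) and minimality, $0>\mathcal E(A)\ge2K(\gamma_1-1)b_1$. Hence $\gamma_1<1$.

Minimality also gives $2e(A_j)\le G_{k-1}(|A_j|)$. By (4), this says $\mathcal E(A_j)\ge(k-1)K\gamma_j(1-\gamma_j)$. Using (1) and (5) again,
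$$\mathcal E(B_{j-1})\ge\mathcal E(B_j)+K(1-\gamma_j)\big((k-1)\gamma_j-2b_j\big).$$
Now $\mathcal E(B_0)<0$, while $\mathcal E(B_t)\ge0$ for $t\ge1$. Therefore
$$\sum_{j\le t}(1-\gamma_j)\big((k-1)\gamma_j-2b_j\big)<0\qquad(1\le t\le N).$$
The weights $\gamma_j/(1-\gamma_j)$ are positive and nonincreasing, so Abel summation yields
$$0>\sum_j\gamma_j\big((k-1)\gamma_j-2b_j\big)=k\sum_j\gamma_j^2-x^2.$$
We also have $\sum\gamma_j^2<x$. Hence $k\sum\gamma_j^2<xy$, where $y=\min\{x,k\}$.

By the choice of $i$,
$$\Big(1-\frac2n\Big)D(A)\le\frac1m\sum_jG_{k-1}(|A_j|)<\tbinom k2-k+y.$$
On the other hand, $D(A)>\binom k2-1+y$. Combining these inequalities gives
$$(n-k)(k-1)<2(y-1).$$
This is false for $n\ge k+2$, because $y\le k$. It is false for $n=k+1$, because then $y\le(k+1)/2$. This proves the inequality. The last assertion of the theorem follows from Lemma 4, since $R_k(j\cdot k!)=0$. ∎

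## 4. A stability theorem independent of $n$

Call $A$ *$(k,\theta)$-sparse* if $|A\cap Z|\le\theta\,k!$ for every face $Z$ of order at most $k$.

**Theorem 5.** For each $\theta\in(0,1)$ there are $\varepsilon,C,k_1>0$ such that the following holds for all $n$ and all $k\ge k_1$. If $A\subseteq S_n$ is $(k,\theta)$-sparse and $|A|=\mu(k+1)!$ with $0<\mu\le1$, then
$$D(A)\le\tbinom k2-(1-\theta)(k-k_1)+Ck\mu^\varepsilon.$$

*Proof.* Put $c=1-\theta$, $\varepsilon=\theta^2/64$ and $k_1=\lceil16/\theta\rceil$. Choose $C\ge8/(\varepsilon\theta)$ so that $(2/C)^{1/\varepsilon}\le\theta^3/64$. Write
$$\alpha_k=\tbinom k2-c(k-k_1),\qquad\text{so that}\qquad \alpha_k\ge\tbinom k2-k+\theta k.$$
Theorem 1, with parameters $k$ and $k-1$ respectively, gives
$$D(A)\le\tbinom k2+\mu k,\qquad\qquad D(X)\le\tbinom k2-k+k|X|/K\quad\text{for all }X\ne\emptyset.\tag{7}$$

We use induction on $k$. The first bound in (7) proves the case $k=k_1$.

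Let $k>k_1$, and let $A$ be a counterexample of smallest size $m$. Put $y=C\mu^\varepsilon$, so that
$$D(A)>D_0:=\alpha_k+ky.$$
The first bound in (7) gives $y<2$, and hence $\mu\le\theta^3/64$. If $A$ lay in a face of order at most $k$, then $m\le\theta K$, and the second bound would give $D(A)\le\alpha_k$. So we may take $A$ reduced, with $n\ge k+1$.

Let $\varphi(t)=Ck\,(t/(k+1)!)^\varepsilon$. Let $Z$ be a proper face meeting $A$, and put $P=A\cap Z$, $a=|P|$ and $b=m-a>0$. By minimality, $2e(A\setminus P)\le b(\alpha_k+\varphi(b))$. By concavity, $\varphi(m)-\varphi(b)\ge\varepsilon a\varphi(m)/m$. Therefore
$$2e(P)+2e(P,A\setminus P)>a\big(\alpha_k+\varphi(m)\big)+\varepsilon ab\,\varphi(m)/m.\tag{8}$$

*Step 1: the sections are small.* We have $e(P,A\setminus P)\le b$ by (1), and $2e(P)\le a(\alpha_k+\varphi(m))$ by minimality. Thus (8) gives
$$a<\frac{2m}{\varepsilon\varphi(m)}\le\frac{4K}{\varepsilon C}\le\frac{\theta K}2.$$
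Now (7) gives $2e(P)\le a(\alpha_k-\theta k/2)$. Substituting this into (8) gives $2b>a\theta k/2$, so
$$a<\frac{4m}{\theta k}.\tag{9}$$

*Step 2: the sections are $(k-1,\theta)$-sparse.* Suppose $Z$ has order at most $k-1$. Then it prescribes at least two positions. Fix two of them, and consider the two corresponding cells. A neighbour of $\sigma\in P$ lies in one of these cells, unless it arises from $\sigma$ by swapping the two positions. So (1) and (9) give
$$e(P,A\setminus P)\le \frac{8m}{\theta k}+a.$$
Also $2e(P)\le a\binom{k-1}2\le a(\alpha_k-\theta k+1)$. By (8), $a(\theta k-3)<16m/(\theta k)$. Hence
$$a<\frac{32m}{\theta^2k^2}\le\frac{64\mu}{\theta^2}(k-1)!\le\theta(k-1)!.$$

*Step 3: averaging.* Put $p_{ij}=|A_{ij}|/m$ and $d_i=2e_i(A)/m$. By Steps 1 and 2, the induction hypothesis applies to every nonempty section and gives
$$D(A_{ij})\le\alpha_{k-1}+(k-1)\,y\,\big((k+1)p_{ij}\big)^\varepsilon.$$
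By (2), $d_i\le n-1-\sum_{j<j'}|p_{ij}-p_{ij'}|$. Together with (9), this yields
$$n\sum_jp_{ij}^2-1=\sum_{j<j'}(p_{ij}-p_{ij'})^2\le\frac4{\theta k}(n-1-d_i).$$
Since $t^\varepsilon\le1+\varepsilon(t-1)$ and $n\ge k+1$, it follows that
$$\sum_jp_{ij}\big((k+1)p_{ij}\big)^\varepsilon\le1+\frac{4\varepsilon}{\theta k}\cdot\frac{k+1}n\,(n-1-d_i).$$
Insert these bounds into $D(A)=d_i+\sum_jp_{ij}D(A_{ij})$ and use $y<2$. Then average over $i$, noting that the mean of $d_i$ is $2D(A)/n$. We obtain
$$\Big(1-\frac2n\Big)D(A)\le\alpha_{k-1}+(k-1)y+\frac\theta8\cdot\frac{k+1}n\Big(n-1-\frac{2D(A)}n\Big).$$
This remains true when $D(A)$ is replaced by the smaller number $D_0$. Thus
$$k-1-c+y-\frac{2D_0}n\le\frac\theta8\cdot\frac{k+1}n\Big(n-1-\frac{2D_0}n\Big).\tag{10}$$

Write $D_0=\binom k2-kz$. By (7) and the definition of $D_0$, we have $-\mu\le z\le1$. Put
$$\tau=\frac{(n-k)(k+1)}n\ge1,\qquad u=\tau\,\frac{k-1-2z}{k+1}.$$
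Then $2D_0/n=k-1-2z-u$ and $(1-4/k)\tau\le u\le\tau$. The left side of (10) equals
$$u+2z+y-c\ \ge\ \tau(\theta-4/k-2\mu)\ >\ \theta\tau/2.$$
The right side equals
$$\frac\theta8\cdot\frac{k+1}n\,(n-k+2z+u)\ \le\ \frac\theta8(\tau+2+\tau)\ \le\ \theta\tau/2.$$
This is a contradiction. ∎

## 5. Proof of Theorem 2

We show that the following holds for every sufficiently large $h$ and each $\lambda\in\{0,1\}$. If
$$2e(A)\le2F(|A|)+\lambda R_h(|A|)\tag{11}$$
holds for all sets of size at most $(h+1)!$, then it holds for all sets.

The case $\lambda=0$ is part (c). For $\lambda=1$, the hypothesis is true by Theorem 1 and Lemma 4, and the conclusion gives (a) and (b).

Let $A\subseteq S_n$ be a reduced counterexample to (11) of smallest size $m$. Write $m=xK$, where $K=k!$ and $1<x\le k+1$. Then $k>h$ and $n\ge k+1$. Put $r=R_k-\lambda R_h$. We have
$$r(t)=(k-1)K\rho(t/K)+r'(t),$$
where $r'$ is a sum of some of the terms defining $R_{k-1}$. So $r'$ is even, subadditive and $K$-periodic, and $0\le r'\le K/4$. By Lemma 4,
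$$\mathcal E(A)<r(m)\le kK/4,\qquad\qquad \mathcal E(X)\ge r(|X|)\quad\text{whenever }|X|<m.\tag{12}$$

We derive a contradiction once $k$ exceeds an absolute constant. All asymptotic estimates below are for $k\to\infty$, and are uniform in $n$, $h$, $\lambda$ and $A$.

### 5.1 An exact local lemma

**Lemma 6.** Suppose $k\ge10$. There is no set $W\subseteq S_n$ of size $(t-p)K$, with $t\in\mathbb Z$ and $p\ge0$, that satisfies all of the following.

- (W1) $\mathcal E(W)\ge r(|W|)$.
- (W2) $\mathcal E(W,\sigma)\le(k-1)p$ for $\sigma\in W$, and $\mathcal E(W,\sigma)\ge-p$ for $\sigma\notin W$.
- (W3) $pK+|W\setminus A|\le0.9K$ and $|A\setminus W|\le0.9K$.

*Proof.* Suppose $W$ exists. Put $H=W\setminus A$ and $J=A\setminus W$, with $|H|=\eta K$ and $|J|=\zeta K$. Let $z=p+\eta$. Since $H$ and $J$ are disjoint, $\mathcal E(H,J)\le\eta\zeta K$.

Expand $\mathcal E(A)$ using $1_A=1_W-1_H+1_J$. By (12), (W1) and (W2),
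$$\mathcal E(A)\ge r(|W|)+r(|H|)+r(|J|)-2(k-1)p\eta K-2z\zeta K.$$
The three $r'$ terms sum to at least $r'(m)$. Also $\rho(p)+\rho(\eta)-2p\eta=\rho(z)$, because $z\le 1$. Therefore
$$\mathcal E(A)\ge r'(m)+K\big[(k-1)(\rho(z)+\rho(\zeta))-2z\zeta\big].$$
By (3) and (W3),
$$(k-1)\big(\rho(z)+\rho(\zeta)-\rho(\zeta-z)\big)=2(k-1)\min\{\zeta(1-z),\,z(1-\zeta)\}\ge2z\zeta.$$
Since $x=t-z+\zeta$, we get $\mathcal E(A)\ge r(m)$. This contradicts (12). ∎

It remains to construct such a set $W$.

### 5.2 The case $n=k+1$

By complementation and minimality, $m\le n!/2$. Let $L=\binom n2\mathrm{Id}-M$ be the Laplacian. Let $U$ be the span of the indicators of the cells, and let $\Pi$ be the orthogonal projection onto $U$. We use two known results.

**Spectrum** ([2]; see also [1, 3]). For $n\ge4$, every eigenvalue of $L$ on $U^\perp$ is at least $2n-2$.

**Filmus's theorem** ([5, Theorem 1.1]). Suppose $|A|\le n!/2$ and $\|1_A-\Pi1_A\|^2\le\epsilon\,n!$. Then there is a family of cells, with $O(\epsilon n^2)$ intersecting pairs, whose union differs from $A$ in $O(\epsilon\,n!)$ permutations. The implied constants are absolute.

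Since $n=k+1$, we have $\mathcal E(g)=\langle g,Lg\rangle-n\|g\|^2+(\sum g)^2/K$ for every function $g$. Moreover, $\mathcal E(g)$ is unchanged when an element of $U$ is added to $g$. Hence
$$\mathcal E(g)\ge(k-1)\|g-\Pi g\|^2.\tag{13}$$

Choose a family $\mathcal T$ of distinct cells that minimises $\|g\|$, where
$$w=\sum_{T\in\mathcal T}1_T,\qquad g=1_A-w.$$
By (12) and (13), Filmus's theorem applies with $\epsilon=O(1/n)$. Two distinct intersecting cells share exactly $K/k$ permutations, so the family it provides has $\sum w(w-1)=O(K)$. Our minimiser therefore satisfies $\|g\|^2=O(K)$. As $g$ is integer-valued, we also have $\|g\|_1\le\|g\|^2$.

**Claim.** $\|g\|^2\le(\frac12+o(1))K$.

*Proof.* Let $\bar g=O(1/n)$ be the mean of $g$. For each cell $T$, let $\delta_T$ be the mean of $g$ on $T$, and put $\beta_T=\delta_T-\bar g$. The array $(\beta_{T_{ij}})$ has zero row and column sums. Comparing means on cells shows that $\Pi g=\bar g+\frac{n-1}n\sum_T\beta_T1_T$. Thus
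$$\|\Pi g\|^2=\frac{n-1}nK\sum_T\beta_T^2+o(K).\tag{14}$$
In particular, $\sum\beta_T^2=O(1)$.

We first show that $|\beta_T|\le\frac12+o(1)$ for every cell $T$.

- If $T\in\mathcal T$, then $g\le0$ on $T$. Removing $T$ from $\mathcal T$ does not decrease $\|g\|$, so $\delta_T\ge-\frac12$.
- If $T\notin\mathcal T$, then adding $T$ does not decrease $\|g\|$, so $\delta_T\le\frac12$. Also $\delta_T\ge-|\mathcal T|/k$, and $|\mathcal T|=x-\sum g/K\le n/2+O(1)$.

Call $T$ *small* if $|\beta_T|\le n^{-1/10}$, and *large* otherwise. The function $\ell=\sum_{T\text{ small}}\beta_T1_T$ changes by at most $4n^{-1/10}$ along any edge. Since $L1_T=n1_T-1$ and $g$ is integer-valued,
$$nK\sum_{T\text{ small}}\beta_T^2=\langle g,L\ell\rangle\le4n^{-1/10}\sum_{\text{edges }\sigma\pi}|g(\sigma)-g(\pi)|\le4n^{-1/10}\langle g,Lg\rangle.$$
Here $\langle g,Lg\rangle\le\mathcal E(g)+n\|g\|^2=O(nK)$, because $\mathcal E(g)=\mathcal E(A)$. So $\sum_{T\text{ small}}\beta_T^2=o(1)$.

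There are $N=O(n^{1/5})$ large cells. Let $v(\sigma)$ be the number of them that contain $\sigma$. Then $\|(v-1)_+\|^2\le\sum v(v-1)\le N^2K/k=o(K)$. By Cauchy–Schwarz,
$$K\sum_{T\text{ large}}|\beta_T|\le\langle|g|,v\rangle+NK|\bar g|\le\|g\|_1+o(K)\le\|g\|^2+o(K).$$

Combining these estimates with (14) gives $\|\Pi g\|^2\le\frac12\|g\|^2+o(K)$. By (12) and (13), $\|g-\Pi g\|^2\le(\frac14+o(1))K$. Adding the two bounds proves the claim. ∎

Let $W=\bigcup\mathcal T$ and $t=|\mathcal T|$, and define $p\ge0$ by $|W|=(t-p)K$. We check the three conditions of Lemma 6.

*(W3).* We have $\|g\|_1=pK+|W\setminus A|+|A\setminus W|$, so (W3) follows from the Claim. In particular, $\mathcal T$ is nonempty.

*(W1).* Take $T\in\mathcal T$. By (W3), $|W\setminus T|<m$. Hence $\mathcal E(W)=\mathcal E(W\setminus T)\ge r(|W|-K)=r(|W|)$.

*(W2).* If $\sigma\notin W$, then $\deg_W(\sigma)\le t$, and (6) gives $\mathcal E(W,\sigma)\ge-p$.

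If $\sigma\in W$, order $\mathcal T$ so that the first cell contains $\sigma$. Let $t'$ be the number of cells, including the first, that are disjoint from all earlier cells. Each of the other cells overlaps an earlier one in $K/k$ permutations, so $t-t'\le kp$. The $t'$ cells are pairwise disjoint, and each one after the first contains a neighbour of $\sigma$. Thus $\deg_W(\sigma)\ge\binom k2+t'-1$, and (6) gives
$$\mathcal E(W,\sigma)\le t-t'-p\le(k-1)p.$$

This contradicts Lemma 6.

### 5.3 The case $n\ge k+2$

Let $Z$ be a proper face meeting $A$, and write $|A\cap Z|=aK$ and $|A\setminus Z|=bK$. Then (1), (5), (12) and the subadditivity of $r'$ give
$$b\ \ge\ \frac{e(A\cap Z,A\setminus Z)}K\ >\ ab+\frac{k-1}2\big(\rho(a)+\rho(b)-\rho(a+b)\big).\tag{15}$$
In particular, **every proper face contains fewer than $K$ elements of $A$**. From (12) we also obtain
$$D(A)\ge\tbinom k2+x-k\rho(x)/x-2.\tag{16}$$

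*Finding a dense face.* All faces of order at most $k+1$ are proper. So for each fixed $\theta\in(0,1)$, the set $A$ is $(k+1,\theta)$-sparse once $k$ is large. Apply Theorem 5 with parameter $k+1$ and $\mu=m/(k+2)!\le1/k$. It gives
$$D(A)\le\tbinom k2+\theta k+o(k).$$
By (16), $x-k/(4x)\le\theta k+o(k)$. Since $\theta$ is arbitrary, $x=o(k)$.

Suppose $A$ were $(k,0.8)$-sparse. Theorem 5, now with parameter $k$ and $\mu=x/(k+1)=o(1)$, would give $D(A)\le\binom k2-0.2k+o(k)$. This contradicts (16), because $\rho(x)/x\le3-2\sqrt2<0.18$ for all $x\ge1$.

Hence some face $Z$ of order $k$ has $0.8<a<1$. Fix this face.

*Finding a second face.* Choose two positions prescribed by $Z$, and let $Z'$ be the face obtained from $Z$ by swapping the values at these positions. Write $|A\cap Z'|=a'K$, so that $a'<1$.

Every neighbour of $Z$ lies in $Z'$ or in one of the two cells containing $Z$ at the chosen positions. Each of these cells contains fewer than $(1-a)K$ elements of $A\setminus Z$. So (1) and (15) give
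$$ab<2(1-a)+a'.\tag{17}$$
In particular, $b<3/a-2<7/4$. By (3) and (15),
$$(1-a)b>(k-1)\min\big\{a\{b\},\,(1-a)(1-\{b\})\big\}.$$

- If $b<1$, the minimum must be attained by the second term, since $(k-1)a>1-a$. This gives $b>1-1/k$.
- If $1\le b<7/4$, it must be attained by the first term, since $(k-1)(2-b)>b$. This gives $b<1+1/k$.

Thus $|b-1|<1/k$. For $k\ge100$, inequality (17) then gives $a'>3a-2-1/k>0.39$.

Take $W=Z\cup Z'$, with $t=2$ and $p=0$. Every element of $W$ has $\binom k2+1$ neighbours in $W$, and every other permutation has at most two. By (6), $\mathcal E(W,\sigma)$ is zero on $W$ and nonnegative elsewhere. This gives (W2). It also gives $\mathcal E(W)=0=r(2K)$, which is (W1). Finally,
$$|W\setminus A|=(2-a-a')K<0.81K,\qquad |A\setminus W|=(b-a')K<0.62K,$$
which gives (W3).

This contradicts Lemma 6 and completes the proof of Theorem 2. ∎
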